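# Deformations of Fukaya categories of Calabi–Yau divisor complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the complement of a smooth hyperplane section in a projective Calabi–Yau manifold $X$ of dimension at least $3$. We prove that the closed–open map from the symplectic cohomology of $M$ to the Hochschild cohomology of its compact Fukaya category is an isomorphism if and only if $M$ contains a closed exact Lagrangian brane. This proves Conjecture 4 of Seidel's ICM 2002 address and determines how far it extends among such complements.

For every $X$ we construct a finite-dimensional weak dual of the wrapped Fukaya category, which removes the curvature problem. If $X$ has a nodal degeneration, we show that every formal A$_\infty$ deformation of either Fukaya category is geometric: it comes from the compactification $X$ and a B-field.

## 1. Introduction

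Seidel [Se02] proposed to reach the Fukaya category of a projective Calabi–Yau manifold $X$ in two steps. One first removes a smooth hyperplane section $D$ and studies the Fukaya category $\mathcal F(M)$ of closed exact Lagrangians in $M=X\smallsetminus D$. One then puts $D$ back, which deforms $\mathcal F(M)$. To control the second step, he conjectured that the closed–open map
$$\mathrm{SH}^\bullet(M)\longrightarrow \mathrm{HH}^\bullet(\mathcal F(M))\tag{1.1}$$
is an isomorphism when $X$ belongs to an anticanonical Lefschetz pencil with base locus $D$ [Se02, Conjecture 4]. He remarked that this hypothesis was made out of caution, and that "it is not clear where to draw the line".

For surfaces with stops, Barmeier, Schroll and Wang [BSW] determined the whole deformation theory. They avoid curved deformations by passing to a proper weak generator, and they show that every deformation comes from a partial compactification. Lu and Wang [LW] have since treated the symmetric square of an annulus.

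In higher dimensions, the analogue of (1.1) for the wrapped category is an isomorphism by [Ga, CDGG]. The statement for closed Lagrangians is known in cases where an explicit generating collection or a mirror is available. These include punctured tori [LP] and many Milnor fibres [LU]; see also [GHHPS, §5.1] for toric hypersurfaces. Sheridan's versality theorems [Sh20] take the surjectivity of the closed–open map in degree $2$ as an input.

For a general $X$, no generating collection of closed Lagrangians is known. We show that a single Lagrangian is enough.

### 1.1. Main results

Let $X$ be a connected smooth complex projective variety of dimension $n$ with trivial canonical bundle, let $D$ be a smooth hyperplane section, and let $M=X\smallsetminus D$. A *brane* is a nonempty closed embedded exact Lagrangian in $M$ with a grading and a spin structure.

We write $\mathcal W$ for the category of perfect modules over the wrapped Fukaya category of $M$. An object $Q\in\mathcal W$ is *proper* if $\operatorname{Hom}^\bullet(Q,G)$ is finite-dimensional for all $G$. Branes are proper.

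**Hochschild cohomology**

**Theorem A** (Theorem 4.4). *For $n\ge3$ the following are equivalent:*

1. *$M$ contains a brane;*
2. *$\mathcal F(M)$ split-generates all proper objects of $\mathcal W$;*
3. *the map (1.1) is an isomorphism.*

*In this case $\mathcal F(M)$ is split-generated by finitely many images of any one brane under symplectomorphisms of $M$.*

Seidel's conjecture follows, since the vanishing cycles of his pencil are branes (Corollary 4.5).

**Weak duality and the curvature problem**

The next result needs no hypothesis on branes.

**Theorem B** (Theorem 3.2). *For $n\ge 3$ the category $\mathcal W$ has a proper weak generator $P_1\oplus\dots\oplus P_r$. Its endomorphism algebra is finite-dimensional, has the same deformation theory as $\mathcal W$, and admits no curved deformations.*

**Deformations**

We say that $X\subset\mathbb P^N$ has a *nodal degeneration* if it is a fibre of a flat family in $\mathbb P^N$, over a connected smooth curve, in which some fibre has isolated singularities including an ordinary double point. Seidel's hypothesis implies this.

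**Theorem C** (Theorem 5.3). *Suppose that $n\ge3$ and that $X$ has a nodal degeneration. Then $\mathcal F(M)$ and $\mathcal W$ have the same deformation theory, and it is unobstructed of dimension $b_2(X)$. The relative Fukaya category of $(X,D)$, twisted by B-fields, is a semi-universal family. It is universal if $b_1(X)=0$.*

Unlike the families of [BSW], ours are only formal. We do not prove Theorem C under the weaker hypothesis of Theorem A.

The proofs start by adding a stop to $M$. In the resulting partially wrapped category we find, for each Lefschetz thimble $\Delta$, a degree $2$ morphism whose cone $P$ is proper. Moving $D$ around a nodal hyperplane section changes a brane only by copies of $\Delta$. We show that any nonzero such change generates $P$. Since all thimbles are conjugate, one brane generates all the objects $P$.

## 2. Fukaya categories of divisor complements

We work over a field $\Bbbk$ of characteristic $0$ and assume $n\geq2$. We regard $M$ as a Weinstein manifold, graded by the holomorphic volume form of $X$.

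We write $\hom$ for morphism complexes, $\operatorname{Hom}^\bullet$ for their cohomology, and $\langle-\rangle$ for thick closure. Tensor products are derived. Put $\mathcal F=\langle\mathcal F(M)\rangle\subset\mathcal W$.

Let $\Gamma$ be the group of autoequivalences of $\mathcal W$ induced by graded exact symplectomorphisms of $M$ which are cylindrical at infinity. It preserves $\mathcal F$.

### 2.1. Symplectic cohomology

We use the following two results.

**Theorem 2.1.**

1. ([Ga, CDGG]) *The category $\mathcal W$ is homologically smooth, and the closed–open map $\mathrm{SH}^\bullet(M)\to\mathrm{HH}^\bullet(\mathcal W)$ is a ring isomorphism. Its composition with restriction to $\mathcal F(M)$ is (1.1).*
2. ([GP, Theorem 1.1]) *There is a multiplicative spectral sequence*
$$\mathrm H^\bullet(M)\oplus\bigoplus_{k\ge1}\mathrm H^\bullet(\partial M)\,z^k\ \Longrightarrow\ \mathrm{SH}^\bullet(M),\qquad |z|=2,$$
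*whose differentials lower the power of $z$. Here $\partial M$ is the normal circle bundle of $D$.*

**Lemma 2.2.** *We have $\mathrm{SH}^0(M)=\Bbbk$, $\mathrm{SH}^1(M)=\mathrm H^1(X)$ and $\mathrm{SH}^2(M)=\mathrm H^2(M)\oplus\Bbbk b$, where $b$ is not nilpotent. If $n\ge3$, then $\mathrm H^2(M)=\mathrm H^2(X)/[D]$, and hence $\dim \mathrm{SH}^2(M)=b_2(X)$.*

*Proof.* In degrees $\le2$, the first page consists of $\mathrm H^{\le2}(M)$ and the class $z$. We first show that $z$ survives, that is, that the connecting map $\mathrm{SH}^2_+(M)\to\mathrm H^3(M)$ vanishes.

This map is compatible with the map to the $S^1$-equivariant theory [BO]. After a perturbation, each Reeb orbit contributes Floer generators in two degrees $j,j+1$ with $j\geq 2$. It contributes to the equivariant positive part only in degree $j+1$. So the equivariant positive part vanishes in degree $2$. Since $\mathrm H^\bullet(M)$ injects into its equivariant version $\mathrm H^\bullet(M)\otimes \mathrm H_{-\bullet}(BS^1)$, the connecting map is zero.

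Let $b$ lift $z$. Then $b^k$ has leading term $z^k$. No differential hits this term, because classes with a higher power of $z$ have degree at least $2k+2$. Thus $b^k\neq0$.

The statements about $\mathrm H^1$ and $\mathrm H^2$ follow from the Gysin sequence and the Lefschetz theorems, as in [Se02, §1]. ∎

### 2.2. Lefschetz thimbles

Choose a Lefschetz pencil of hyperplane sections of $X$ containing $D$. It presents $M$ as a Lefschetz fibration over $\mathbb C$ [Se08, §19]. The fibre $F$ is a member of the pencil minus the base locus. Let $\Delta_1,\dots,\Delta_r$ be a distinguished basis of thimbles, with vanishing cycles $\delta_i\subset F$.

The monodromy $\mu=\tau_{\delta_1}\cdots\tau_{\delta_r}$ is isotopic to the fibred Dehn twist along $\partial F$. If the volume form of the fibre of a pencil vanishes to order $a$ along the base locus, the graded monodromy shifts closed Lagrangians by $2a+2$; see [Se00], and [Se02, §3] for $a=0$. Here $a=1$ by adjunction, so
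$$\mu(\delta_i)\simeq\delta_i[4].\tag{2.1}$$

Let $\mathcal B$ be the category of perfect modules over the partially wrapped Fukaya category of $M$, with a stop at a fibre at infinity. Let $\iota\colon\mathcal W(F)\to\mathcal B$ be the Orlov functor.

**Theorem 2.3.**

1. ([GPS, Corollary 1.17 and Theorem 1.20]) *The thimbles form a full exceptional collection in $\mathcal B$. In particular, $\mathcal B$ has finite-dimensional morphism spaces. The category $\mathcal W$ is the idempotent completion of the quotient of $\mathcal B$ by the image of $\iota$.*
2. ([Sy]) *The functor $\iota$ is spherical. Its right adjoint $\rho$ is restriction to the fibre, so that $\rho\Delta_i\simeq\delta_i$ for suitable gradings. Its cotwist $\operatorname{cone}(\mathrm{id}\to\rho\iota)[-1]$ is $\mu^{-1}$.*

Thus there is an autoequivalence $T$ of $\mathcal B$ and an exact triangle
$$\iota\rho\longrightarrow\mathrm{id}\xrightarrow{\ \sigma\ }T.\tag{2.2}$$
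The composite $\rho\to\rho\iota\rho\to\rho$ is the identity. Hence $\rho(\sigma)=0$ and $\rho T\simeq\mu^{-1}\rho[2]$. By (2.1),
$$\rho T^k\Delta_i\simeq\delta_i[-2k].\tag{2.3}$$

### 2.3. Monodromy of the divisor

**Proposition 2.4.** *Let $n\ge3$.*

1. *The group $\Gamma$ takes any $\Delta_i$ to any $\Delta_j$.*
2. *There are $g\in\Gamma$ and an integer $c\ne0$ such that $g\Delta_1\simeq\Delta_1[c]$, and such that $gG\simeq G$ in $\mathcal W/\langle\Delta_1\rangle$ for every $G$.*

*Proof.* (1) Consider the space of triples consisting of a Lefschetz pencil, a smooth member, and a vanishing path ending at that member. This space is connected. Indeed, we can slide the smooth member along the path until it is close to the singular one. The pencils with a chosen singular member form a connected space, because the dual variety of $X$ is irreducible.

A path of triples gives a deformation of graded Liouville manifolds, each containing a thimble. By Moser's argument, it gives a graded exact symplectomorphism of $M$ taking $\Delta_i$ to a disk isotopic to $\Delta_j$. Shifts belong to $\Gamma$, so the claim follows.

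(2) The manifold $M$ is obtained from $F\times\mathbb D^2$ by attaching Weinstein handles along Legendrian lifts of the $\delta_i$. The cocores of these handles are the thimbles [GiP, GPS]. Let $M_0$ be the subdomain obtained by omitting the first handle. Its boundary is an open book with page $F$ and monodromy $\mu_0=\tau_{\delta_1}^{-1}\mu$. The attaching sphere $\Lambda$ of the first handle is the lift of $\delta_1$ in one page.

Move $\Lambda$ once around the open book. It arrives at the lift of $\mu_0(\delta_1)$. Up to isotopy, $\mu$ is the identity near $\delta_1$, and $\tau_{\delta_1}$ restricts to the antipodal map of $\delta_1$. We therefore obtain a Legendrian isotopy from $\Lambda$ to itself which induces the antipodal map.

Extend this to a contact isotopy and cut it off in a collar of $\partial M_0$. The time-one map extends over the handle by $-\mathrm{id}$. This gives an exact symplectomorphism $g$ of $M$ which preserves $\Delta_1$ and is the identity on a slightly smaller copy of $M_0$. We grade $g$ trivially there.

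Viterbo restriction identifies the idempotent completion of $\mathcal W/\langle\Delta_1\rangle$ with $\mathcal W(M_0)$ [GPS, Proposition 11.2]. So $g$ fixes every object of the quotient.

On the handle, $g$ shifts the gradings of the core and the cocore by the same amount. This amount is the shift acquired by $\Lambda$ along the isotopy. We have $\tau_{\delta_1}\delta_1=\delta_1[2-n]$, so (2.1) gives $\mu_0\delta_1\simeq\delta_1[n+2]$. The rotation of the base changes this by $2$, as in (2.3). Hence $c=\pm n$. ∎

## 3. Weak duality and the curvature problem

For an annulus with one stop, [BSW, §5.1] replaces an arc with endomorphism algebra $\Bbbk[t]$, $|t|=2$, by the cone of $t$. We now do the same for thimbles. The morphism $t$ below is modelled on the second natural transformation in Seidel's noncommutative pencils [Se18]. We only need it on single objects.

**Proposition 3.1.** *Morphism spaces in $\mathcal W$ are bounded below. For each thimble $\Delta=\Delta_i$ there is $t\in\operatorname{Hom}^2_{\mathcal W}(\Delta,\Delta)$ such that $P=P_i=\operatorname{cone}(t\colon\Delta[-2]\to\Delta)$ has the following properties.*

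1. *$\operatorname{Hom}^\bullet(P,G)$ and $\operatorname{Hom}^\bullet(G,P)$ are finite-dimensional for all $G\in\mathcal W$.*
2. *$\operatorname{Hom}^\bullet(\Delta,P)$ has a basis of two elements, of degrees $0$ and $n+1$.*
3. *$\operatorname{Hom}^\bullet(\Delta,\Delta)$ is a free $\Bbbk[t]$-module on two elements, of degrees $0$ and $n+1$.*
4. *$\operatorname{Hom}^\bullet(P,P)$ has a basis of four elements, of degrees $-1,0,n,n+1$.*

*Proof.* Write $\delta=\delta_i$. Since $\rho(\sigma)=0$, the telescope of $\Delta\to T\Delta\to T^2\Delta\to\cdots$ is right orthogonal to the image of $\iota$. By (2.2) and (2.3), the cones of these maps are the objects $\iota\delta[1-2k]$ for $k\geq0$. Hence
$$\operatorname{Hom}^\bullet_{\mathcal W}(G,\Delta)=\operatorname{colim}_k\operatorname{Hom}^\bullet_{\mathcal B}(G,T^k\Delta)\qquad(G\in\mathcal B),$$
and this space is bounded below. The thimbles generate $\mathcal W$, so the first assertion follows.

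Evaluate (2.2) at $\Delta$ and apply $\hom_{\mathcal B}(-,T\Delta)$. We obtain a triangle
$$\hom_{\mathcal B}(T\Delta,T\Delta)\longrightarrow\hom_{\mathcal B}(\Delta,T\Delta)\xrightarrow{\ \rho\ }\hom(\delta,\delta[-2]).$$
The first term has cohomology $\Bbbk$. The last has cohomology $\mathrm H^\bullet(S^{n-1})[-2]$. The connecting map vanishes for degree reasons. So $\operatorname{Hom}_{\mathcal B}^\bullet(\Delta,T\Delta)$ has a basis $\sigma,t,y$ of degrees $0,2,n+1$, and $\rho(t)$ is an isomorphism.

Put $P=\operatorname{cone}(t\colon\Delta[-2]\to T\Delta)\in\mathcal B$. Then $\rho P=0$. The two adjoints of a spherical functor differ by an autoequivalence, so $P$ is orthogonal to the image of $\iota$ on both sides. Morphisms to and from $P$ are therefore the same in $\mathcal B$ and in $\mathcal W$. This proves (1). It also proves (2), with basis the images of $\sigma$ and $y$.

In $\mathcal W$ the morphism $\sigma$ is invertible, and we use it to identify $T\Delta$ with $\Delta$. The map $\operatorname{Hom}^\bullet(\Delta,\Delta)\to\operatorname{Hom}^\bullet(\Delta,P)$ is then surjective. So multiplication by $t$ is injective, with cokernel spanned by $1$ and $y$. Together with boundedness below, this gives (3).

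Finally, precomposition with $t$ vanishes on $\operatorname{Hom}^\bullet(\Delta,P)$ for degree reasons, which gives (4). ∎

Let $\mathcal P\subset\mathcal W$ be the full subcategory on $P_1,\dots,P_r$. Following [BSW], we call it the *weak dual* of $\mathcal W$.

A *deformation* of an A$_\infty$ category over a local Artinian algebra is a Maurer–Cartan element of its Hochschild complex, up to gauge equivalence. Curvature is allowed.

**Theorem 3.2.**

1. *The proper objects of $\mathcal W$ are exactly the objects of $\langle\mathcal P\rangle$.*
2. *The restricted Yoneda functor from $\mathcal W$ to $\mathcal P$-modules is fully faithful. In particular, $\bigoplus_iP_i$ is a weak generator.*
3. *Restriction of Hochschild cochains from $\mathcal W$ to $\mathcal P$ is a quasi-isomorphism of DG Lie algebras.*
4. *If $n\geq3$, every deformation of $\mathcal W$ corresponds to an uncurved deformation of a minimal model of $\mathcal P$.*

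The proof is a completion argument of the kind used in [Ke] and [LU].

*Proof.* For a $\mathcal W$-module $G$ there is a unique triangle $G'\to G\to G''$ in which $G'$ lies in the localizing subcategory generated by $\mathcal P$ and $G''$ is right orthogonal to $\mathcal P$. Let
$$Z_i=\operatorname{hocolim}\bigl(\Delta_i\xrightarrow{t}\Delta_i[2]\xrightarrow{t}\Delta_i[4]\to\cdots\bigr).$$
The fibre of $\Delta_i\to Z_i$ is built from shifts of $P_i$. For a proper object $Q$ we have
$$\operatorname{Hom}^j(Q,Z_i)=\operatorname{colim}_k\operatorname{Hom}^{j+2k}(Q,\Delta_i)=0.\tag{3.1}$$
Hence $\Delta_i''=Z_i$, and $G''\in\langle Z_1,\dots,Z_r\rangle$ for all $G\in\mathcal W$.

If $Q$ is proper, then $Q\to Q''$ vanishes by (3.1). So $Q$ is a summand of $Q'$. Being compact, it lies in $\langle\mathcal P\rangle$ by [Ne]. This proves (1).

For $H\in\mathcal W$ and fixed $j$, the groups $\operatorname{Hom}^j(\Delta_i[2k],H)$ vanish for large $k$, by Proposition 3.1. Thus $\hom(Z_i,H)\simeq0$, and therefore
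$$\hom(G'',H)\simeq0\qquad\text{for all }G,H\in\mathcal W.\tag{3.2}$$
Morphisms between the restrictions of $G$ and $H$ to $\mathcal P$ are computed by $\hom(G',H)$. So (3.2) gives (2).

The restriction map in (3) is obtained by applying $\operatorname{RHom}_{\mathcal W^{\mathrm e}}(-,\mathcal W)$ to the bimodule map $\mathcal W\otimes_{\mathcal P}\mathcal W\to\mathcal W$. The cone of this map represents $G\mapsto G''$. So the fibre of restriction is the Hochschild complex of $\mathcal W$ with coefficients in $(G,H)\mapsto\hom(G'',H)$. It is acyclic by (3.2).

By (3), the two categories have the same deformations. Curvature terms on a minimal model of $\mathcal P$ take values in the groups $\operatorname{Hom}^2(P_i,P_i)$. These vanish for $n\ge3$ by Proposition 3.1(4). ∎

## 4. Generation by a single Lagrangian

In this section $n\geq3$, except in Corollary 4.5. Put $\Delta=\Delta_1$, $P=P_1$ and $E=\hom_{\mathcal W}(\Delta,\Delta)$. We identify $\langle\Delta\rangle$ with the category of perfect right $E$-modules.

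We use strictly unital minimal models for $E$ and its modules. By Proposition 3.1(3), we have $E=\Bbbk\oplus\bar E$, where $\bar E$ lies in degrees $\ge2$ and is finite-dimensional in each degree. This has three consequences.

- The reduced bar construction of $E$ lies in degrees $\ge0$, is $\Bbbk$ in degree $0$, and is finite-dimensional in each degree.
- If $N$ and $N'$ are nonzero modules with lowest degrees $a$ and $a'$, then the cohomology of $N\otimes_EN'$ is nonzero and has lowest degree $a+a'$.
- Every operation on a minimal module or bimodule with inputs in $\bar E$ strictly raises the degree.

### 4.1. The effect of monodromy on a proper object

The first lemma uses a large shift to force a vanishing, as Seidel does in [Se02, §3].

**Lemma 4.1.** *Let $Q$ be proper with $\operatorname{Hom}^\bullet(\Delta,Q)\neq0$, and let $g$ be as in Proposition 2.4. Then, for some $k\in\mathbb Z$, there is a morphism $Q\to g^kQ$ whose cone is a nonzero object of $\langle\Delta\rangle$.*

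*Proof.* There is an exact triangle
$$\hom(\Delta,g^kQ)\otimes_E\hom(Q,\Delta)\longrightarrow\hom_{\mathcal W}(Q,g^kQ)\longrightarrow\hom_{\mathcal W/\langle\Delta\rangle}(Q,g^kQ).$$
Both factors on the left have finite-dimensional cohomology, by Theorem 3.2(1) and Proposition 3.1(1). Moreover,
$$\operatorname{Hom}^\bullet(\Delta,g^kQ)\cong\operatorname{Hom}^\bullet(\Delta,Q)[kc].\tag{4.1}$$

For $kc\ll0$, the left term of the triangle therefore has no cohomology in degrees $\le1$. So an isomorphism $Q\simeq g^kQ$ in the quotient lifts to a morphism in $\mathcal W$. Its cone vanishes in the quotient, hence lies in $\langle\Delta\rangle$. The cone is nonzero, because (4.1) shows that $Q$ and $g^kQ$ are not isomorphic. ∎

### 4.2. Objects generated by a thimble

The next lemma resembles the Hopkins–Neeman theorem for perfect complexes over a commutative local ring. We do not need $E$ to be commutative or formal.

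**Lemma 4.2.** *If $C\in\langle\Delta\rangle$ is nonzero, then $P\in\langle C\rangle$.*

*Proof.* *Step 1: the element $t$ comes from $\mathrm{HH}^2(E)$.* Regard the class $b$ of Lemma 2.2 as an element of $\mathrm{HH}^2(\mathcal W)$. Suppose that it acts by zero on every $\Delta_i$. Then $b\otimes1$ acts by zero on the bimodules $\Delta_i\boxtimes\Delta_j$, hence nilpotently on every perfect bimodule. The diagonal is perfect by Theorem 2.1(1). So $b$ is nilpotent, a contradiction.

Thus $b$ acts nontrivially on some thimble. By Proposition 2.4(1), a translate of $b$ acts nontrivially on $\Delta$. Since $E^2=\Bbbk t$, it acts by a nonzero multiple of $t$.

Let $K$ be the cone of the resulting bimodule map $E[-2]\to E$. As a right module, $K$ is $P$. Also $C\otimes_EK$ is the cone of a map $C[-2]\to C$, so it lies in $\langle C\rangle$.

*Step 2: the structure of $K$.* By Proposition 3.1(2), a minimal model of $K$ has two basis vectors, of degrees $0$ and $n+1$. The second spans a sub-bimodule. Hence $K$ is the fibre of a bimodule map
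$$\xi\colon\Bbbk\to\Bbbk[-n].$$
Let $\eta$ be the underlying map of right modules. Its fibre is $P$.

Write $E^!=\operatorname{Ext}^\bullet_E(\Bbbk,\Bbbk)$. It lies in degrees $\le0$ and is $\Bbbk$ in degree $0$. Since $P$ is the cone of $t$, the space $\operatorname{Ext}^\bullet_E(P,\Bbbk)$ lies in degrees $0$ and $-1$. The exact sequence
$$(E^!)^{j+n}\xrightarrow{\ \eta\ }(E^!)^j\longrightarrow\operatorname{Ext}^j_E(P,\Bbbk)$$
shows that $(E^!)^j=0$ for $-n<j<-1$. The same holds for left modules, since both Ext spaces are dual to $\operatorname{Tor}^E(\Bbbk,\Bbbk)$.

The bar construction is finite-dimensional in each degree, so the Künneth formula gives
$$\operatorname{Ext}^\bullet_{E^{\mathrm e}}(\Bbbk,\Bbbk)=\operatorname{Ext}^\bullet_{E^{\mathrm{op}}}(\Bbbk,\Bbbk)\otimes E^!.$$
In total degree $-n$, a term with both factors of negative degree would need both degrees to equal $-1$. This is impossible for $n\ge3$. Therefore
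$$\xi=\eta'\otimes1+1\otimes\eta$$
for some map $\eta'$ of left modules.

*Step 3: tensoring with $C$.* The graded vector space $V=\mathrm H^\bullet(C\otimes_E\Bbbk)$ is nonzero, and it is finite-dimensional because $C$ is perfect. The class $\eta'$ induces an endomorphism $\nu$ of $V$ of degree $-n$. By Step 2, $C\otimes_EK$ is the fibre of
$$\nu\otimes1+1\otimes\eta\colon\ V\otimes\Bbbk\longrightarrow V\otimes\Bbbk[-n].$$

Decompose $V$ into homogeneous Jordan blocks for the nilpotent map $\nu$. On a block of size $m$, the displayed map has $\eta$ on the diagonal and identities next to the diagonal. Cancelling these $m-1$ identities leaves $\pm\eta^m$. So a shift of $\operatorname{cone}(\eta^m)$ is a summand of $C\otimes_EK$, for some $m\geq1$.

*Step 4: passing from $\eta^m$ to $\eta$.* Let $\Bbbk[x]$ be the free associative algebra on one generator of degree $-n$. The class $\eta$ defines an exact functor from perfect $\Bbbk[x]$-modules to $E$-modules. It sends $\Bbbk[x]/x^j$ to a shift of $\operatorname{cone}(\eta^j)$.

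The algebra $\Bbbk[x]$ is hereditary. So the cone of $x$ acting on $\Bbbk[x]/x^m$ is the sum of two shifts of $\Bbbk[x]/x$. It follows that $P\in\langle\operatorname{cone}(\eta^m)\rangle\subset\langle C\rangle$. ∎

### 4.3. Seidel's conjecture

**Proposition 4.3.** *Every nonzero $\Gamma$-invariant thick subcategory $\mathcal C\subset\langle\mathcal P\rangle$ is equal to $\langle\mathcal P\rangle$.*

*Proof.* Let $Q\in\mathcal C$ be nonzero. The thimbles generate $\mathcal W$, so $\operatorname{Hom}^\bullet(\Delta_i,Q)\ne0$ for some $i$. By Proposition 2.4(1), we may assume $i=1$.

Lemma 4.1 gives a nonzero object of $\mathcal C\cap\langle\Delta\rangle$. Lemma 4.2 then gives $P_1\in\mathcal C$. Each $P_i$ is the cone of any nonzero degree $2$ endomorphism of $\Delta_i$. Hence $\Gamma$ takes $P_1$ to every $P_i$, and $\mathcal C$ contains $\mathcal P$. ∎

**Theorem 4.4.** *Conditions (1)–(3) of Theorem A are equivalent. If $L$ is any brane, then finitely many objects of $\Gamma L$ split-generate $\mathcal F$.*

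*Proof.* A brane $L$ is proper. It is nonzero, since its endomorphism algebra is $\mathrm H^\bullet(L)$. By Theorem 3.2(1) and Proposition 4.3,
$$\langle\Gamma L\rangle=\mathcal F=\langle\mathcal P\rangle.$$
As $\mathcal P$ has finitely many objects, finitely many objects of $\Gamma L$ suffice. This proves the last assertion, and that (1) implies (2).

Condition (2) implies (3) by Theorem 2.1(1), Theorem 3.2(3) and the Morita invariance of Hochschild cohomology [Ke]. Condition (3) implies (1), because $\mathrm{SH}^0(M)\ne0$. ∎

**Corollary 4.5** (Conjecture 4 of [Se02]). *Suppose that $X$ is a hyperplane section of a smooth projective variety $Y$ with $K_Y\cong\mathcal O(-X)$, and that $X$ belongs to a Lefschetz pencil with base locus $D$. Then (1.1) is an isomorphism.*

*Proof.* Since $\mathrm H^{n,0}(X)\neq0=\mathrm H^{n,0}(Y)$, the pencil has vanishing cycles $V_1,\dots,V_m$ with $m\geq 1$. They are branes in $M$, so Theorem 4.4 applies when $n\geq3$. The case $n=1$ follows from the mirror equivalences of [LP].

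For $n=2$ we adapt the argument of [LU]. The Dehn twist triangle [Se08, Theorem 17.16] also holds for Lagrangian disks in $\mathcal W$. To see this, close the disk to a sphere by attaching a handle, and then apply Viterbo restriction. Hence there is a morphism $\Delta_i\to\tau_{V_1}\cdots\tau_{V_m}\Delta_i$ whose cone lies in $\mathcal F$.

The product of these twists is the fibred twist along $\partial M$. It is Hamiltonian isotopic to the identity up to a shift, and this shift is $2$ by [Se02, §3]. The resulting morphism $\Delta_i\to\Delta_i[2]$ is nonzero, since $\Delta_i$ is not proper. So it is a multiple of $t$, and $P_i\in\mathcal F$. Now apply Theorem 3.2. ∎

**Remark 4.6** (Examples without a pencil). Let $X$ be a real Calabi–Yau threefold with a real point, for instance a real abelian threefold. Let $D$ be cut out by a general positive definite quadric. Each component of the real locus is then a brane, so Theorem A applies. We do not know whether every $M$ contains a brane.

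**Remark 4.7** (Mirror symmetry). Suppose that $M$ contains a brane and that $\mathcal W\simeq\mathrm D^{\mathrm b}(\operatorname{coh}Z)$ for a projective scheme $Z$. The proper objects on the right are the perfect complexes. So Theorem A gives $\mathcal F\simeq\operatorname{per}(Z)$.

## 5. Deformations and compactification

From now on $n\geq3$ and $X$ has a nodal degeneration. We normalize the Kähler form $\omega$ so that $[\omega]$ is Poincaré dual to $D$.

We use the relative Fukaya category of Perutz and Sheridan [PS]. It is a possibly curved deformation of $\mathcal F(M)$ over $\Bbbk[\![q]\!]$, independent of auxiliary choices. Its objects lie in a Liouville subdomain of $M$, which may be taken as large as we wish. Its structure maps count polygons $u$ in $X$ with weight $q^{u\cdot D}$.

### 5.1. Two spheres separated by the divisor

We detect this deformation on a pair of spheres, as Seidel did for the quartic surface [Se15].

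**Lemma 5.1.** *There is a Lagrangian sphere $S\subset X$ which meets $D$ cleanly along an equator.*

*Proof.* Let $X_s$ be the degeneration, and let $p\in X_0$ be an ordinary double point. A general hyperplane through $p$ cuts $X_0$ in a divisor whose only singularity is an ordinary double point at $p$.

By the Morse lemma with parameters, there are local coordinates on $\mathbb P^N$ and nearby hyperplane sections $D_s$, both depending on $s$, such that
$$X_s=\{z_0^2+\dots+z_n^2=a(s),\ z_{n+1}=\dots=z_{N-1}=0\},\qquad D_s=X_s\cap\{z_0=0\}.$$
For small $s\ne0$, both $X_s$ and $D_s$ are smooth.

Deform the Kähler form within its class so that it is standard on a coordinate ball of fixed radius. For small $s\neq0$, the set $X_s\cap\sqrt{a(s)}\,\mathbb R^{n+1}$ is then a sphere as required in $(X_s,D_s)$.

The pairs $(X_s,D_s)$ and $(X,D)$ are connected by a path of smooth pairs with Kähler forms in a constant class. They are therefore symplectomorphic, by Moser's argument and symplectic isotopy extension [Au]. ∎

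Identify a neighbourhood $U$ of $S$ with a disk bundle in $T^*S^n$. Let $h\colon S^n\to[-1,1]$ be the height function which vanishes on $S\cap D$. For small $\varepsilon>0$ put
$$V_\pm=\operatorname{graph}(\pm\varepsilon\,dh).$$

The equator is Lagrangian in $D$. At each of its points, the plane spanned by $\nabla h$ and the fibre direction $dh$ is symplectic, and it is symplectically orthogonal to the equator. It is therefore positively transverse to $D$. This has two consequences for small $\varepsilon$.

- The spheres $V_\pm$ are disjoint from $D$.
- The bigon between $V_-$ and $V_+$ over a meridian has area $4\varepsilon$ and intersection number $1$ with $D$.

In particular the $V_\pm$ are branes. We grade them by transporting one grading of $S$.

For a sphere paired with itself, we use Floer data given by a small Morse function with two critical points. All Floer complexes between the $V_\pm$ then have two generators, of degrees $0$ and $n$. Let $x\colon V_-\to V_+$, $x'\colon V_+\to V_-$ and $e\colon V_-\to V_-$ be the generators of degree $0$. We write $\mu^k$ for the A$_\infty$ operations.

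**Lemma 5.2.** *For small $\varepsilon$ and suitable perturbation data, the relative Fukaya category satisfies*
$$\mu^2(x',x)=\lambda q\,e+O(q^2)\qquad\text{with }\lambda\neq0.$$

*Proof.* The spheres $V_\pm$ are exact in $M$. So the energy of a triangle $u$ with these asymptotics differs from $u\cdot D$ by a constant. The bigon determines this constant. Up to an error which we can make arbitrarily small by shrinking the Hamiltonian terms, the energy is
$$u\cdot D-1+4\varepsilon.$$
Hence there are no triangles with $u\cdot D=0$, and those with $u\cdot D=1$ have energy less than $5\varepsilon$.

Fix a smaller disk bundle $U_0\Subset U$, independent of $\varepsilon$. First take regular perturbation data which differ from the integrable complex structure only near $V_\pm$. By monotonicity, a curve crossing $U\smallsetminus U_0$ has energy bounded below independently of $\varepsilon$. So all triangles with $u\cdot D=1$ lie in $U$.

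Extend the data from $U$ to $T^*S^n$. The same bound confines the triangles in $T^*S^n$ to $U$. The two counts therefore agree. In $T^*S^n$ the spheres $V_\pm$ are Hamiltonian isotopic, so $x$ and $x'$ are isomorphisms. Thus the count $\lambda$ is nonzero.

The data of [PS] also depend on the points where $u$ meets certain small perturbations of $D$. We take them, for these triangles, to be close to the data just used. There is no bubbling, since nonconstant spheres and disks have area at least $1$. Our triangles are finitely many and regular. By positivity of intersections, each meets each auxiliary divisor once and transversely, and for generic data these points are distinct. So the count is unchanged. ∎

### 5.2. The semi-universal family

By Theorem 4.4, we can extend $V_\pm$ to a finite collection of Lagrangian spheres which split-generates $\mathcal F$. Put the spheres in general position, and let $\mathcal A\subset\mathcal F(M)$ be the full subcategory which they span.

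A regular neighbourhood $N$ of their union is homotopy equivalent to a disjoint union of wedges of circles and $n$-spheres. So $\mathrm H^2(N)=0$. Put $d=b_2(X)$. By Lemma 2.2, we can choose $\alpha_1,\dots,\alpha_{d-1}\in\mathrm H^2(X,N;\mathbb Q)$ which restrict to a basis of $\mathrm H^2(M)$.

Let $R=\Bbbk[\![q,s_1,\dots,s_{d-1}]\!]$. We define $\mathcal A_R$ by counting the polygons of the relative Fukaya category with weights
$$q^{u\cdot D}\exp\Bigl(\sum_is_i\langle\alpha_i,u\rangle\Bigr).$$
These weights are multiplicative under gluing, so the A$_\infty$ relations still hold. This is the relative Fukaya category with B-field $\sum_i s_i\alpha_i$. It is uncurved, because the endomorphism complexes vanish in degree $2$.

**Theorem 5.3.** *The categories $\mathcal W$, $\mathcal F(M)$ and $\mathcal A$ have the same deformations. The Kodaira–Spencer map*
$$\mathrm{KS}\colon\Bbbk^d\to\mathrm{HH}^2(\mathcal A)$$
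*of $\mathcal A_R$ is an isomorphism. Every deformation over a complete local Noetherian $\Bbbk$-algebra $R'$ with residue field $\Bbbk$ is induced from $\mathcal A_R$ by a local homomorphism $R\to R'$. This homomorphism is unique if $b_1(X)=0$.*

*Proof.* By Theorems 3.2 and 4.4, the restriction maps between the three Hochschild complexes are quasi-isomorphisms of DG Lie algebras. This gives the first assertion. By Lemma 2.2, $\dim\mathrm{HH}^2(\mathcal A)=d$.

The class $\mathrm{KS}(\partial_{s_i})$ counts polygons $u$ in $M$ with weight $\langle\alpha_i,u\rangle$. Equivalently, it counts polygons with an interior point constrained to a cycle dual to $\alpha_i$. This is the image of $\alpha_i|_M$ under the closed–open map; compare [Sh15, §8.2]. These $d-1$ classes are therefore linearly independent, by Theorem 4.4 and Lemma 2.2.

For a Hochschild cochain $\varphi$ of $\mathcal A$ of degree $2$, let $\ell(\varphi)$ be the coefficient of $e$ in $\varphi^2(x',x)$. We claim that $\ell$ vanishes on coboundaries. Let $\psi$ be a cochain of degree $1$. On the objects $V_\pm$, the differential and the component $\psi^0$ vanish for degree reasons, and $\psi^1$ rescales $x$ and $x'$. So the coboundary of $\psi$ takes on $(x',x)$ the value
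$$\pm\mu^2(\psi^1x',x)\pm\mu^2(x',\psi^1x)\pm\psi^1\mu^2(x',x).$$
This is zero, since $\mu^2(x',x)=0$ in $\mathcal A$.

By Lemma 5.2, we have $\ell(\mathrm{KS}(\partial_q))=\lambda\neq0$. Its proof shows that no triangle in $M$ has inputs $x,x'$ and output $e$. Hence $\ell(\mathrm{KS}(\partial_{s_i}))=0$ for all $i$. It follows that $\mathrm{KS}$ is injective, and so it is an isomorphism.

The family thus defines a morphism from $\operatorname{Spf}R$ to the deformation functor of $\mathcal A$ which is bijective on tangent spaces. Its source is unobstructed, so it is smooth by the standard criterion [Ma]. Therefore every deformation is induced from $\mathcal A_R$.

If $b_1(X)=0$, then $\mathrm{HH}^1(\mathcal A)=0$ by Lemma 2.2. The deformation functor is then pro-representable [Ma], and the morphism is an isomorphism. ∎

**Remark 5.4** (The compactification is determined by the complement). If $b_2(X)=1$, then $R=\Bbbk[\![q]\!]$. Up to an invertible change of the parameter $q$, the relative Fukaya category is then the only one-parameter deformation of $\mathcal F(M)$ which is nontrivial to first order. Seidel anticipated this for hypersurfaces in projective space in the last paragraph of [Se02].

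## References

[Au] D. Auroux, *Asymptotically holomorphic families of symplectic submanifolds*, Geom. Funct. Anal. 7 (1997).

[BSW] S. Barmeier, S. Schroll, Z. Wang, *Deformations of partially wrapped Fukaya categories of surfaces*, arXiv:2512.16354.

[BO] F. Bourgeois, A. Oancea, *The Gysin exact sequence for $S^1$-equivariant symplectic homology*, J. Topol. Anal. 5 (2013); *$S^1$-equivariant symplectic homology and linearized contact homology*, Int. Math. Res. Not. (2017).

[CDGG] B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, *Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors*, arXiv:1712.09126.

[Ga] S. Ganatra, *Symplectic cohomology and duality for the wrapped Fukaya category*, arXiv:1304.7312.

[GHHPS] S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, *Homological mirror symmetry for Batyrev mirror pairs*, arXiv:2406.05272.

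[GPS] S. Ganatra, J. Pardon, V. Shende, *Sectorial descent for wrapped Fukaya categories*, J. Amer. Math. Soc. 37 (2024).

[GP] S. Ganatra, D. Pomerleano, *Symplectic cohomology rings of affine varieties in the topological limit*, Geom. Funct. Anal. 30 (2020).

[GiP] E. Giroux, J. Pardon, *Existence of Lefschetz fibrations on Stein and Weinstein domains*, Geom. Topol. 21 (2017).

[Ke] B. Keller, *Derived invariance of higher structures on the Hochschild complex*, preprint (2003).

[LP] Y. Lekili, A. Polishchuk, *Arithmetic mirror symmetry for genus 1 curves with $n$ marked points*, arXiv:1601.06141.

[LU] Y. Lekili, K. Ueda, *Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures*, J. Topol. 15 (2022).

[LW] X. Lu, Z. Wang, *Hochschild cohomology of the symmetric square of an annulus with stops*, arXiv:2607.25944.

[Ma] M. Manetti, *Lie Methods in Deformation Theory*, Springer, 2022.

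[Ne] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[PS] T. Perutz, N. Sheridan, *Constructing the relative Fukaya category*, arXiv:2203.15482.

[Se00] P. Seidel, *Graded Lagrangian submanifolds*, Bull. Soc. Math. France 128 (2000).

[Se02] P. Seidel, *Fukaya categories and deformations*, Proceedings of the ICM (Beijing, 2002), arXiv:math/0206155.

[Se08] P. Seidel, *Fukaya Categories and Picard–Lefschetz Theory*, European Mathematical Society, 2008.

[Se15] P. Seidel, *Homological mirror symmetry for the quartic surface*, Mem. Amer. Math. Soc. 236 (2015).

[Se18] P. Seidel, *Fukaya $A_\infty$-structures associated to Lefschetz fibrations. VI*, arXiv:1810.07119.

[Sh15] N. Sheridan, *Homological mirror symmetry for Calabi–Yau hypersurfaces in projective space*, Invent. Math. 199 (2015).

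[Sh20] N. Sheridan, *Versality of the relative Fukaya category*, Geom. Topol. 24 (2020).

[Sy] Z. Sylvan, *Orlov and Viterbo functors in partially wrapped Fukaya categories*, arXiv:1908.02317.
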